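\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\dR}{{\mathbf R}}
\newcommand{\dL}{{\mathbf L}}
\newcommand{\tM}{{\widetilde M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\at}{at}
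\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Higher Rational Singularities and an Extension of the Evans--Griffith Criterion to Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\def\thefootnote{}
\footnotetext{Mathematics Subject Classification 2020: 13D02, 14B05, 14J60, 14M10.\\
Keywords: syzygy theorem; splitting criteria; $k$-rational singularities; Atiyah class; Eisenbud operators.}}

\begin{abstract}
The syzygy theorem of Evans and Griffith says that an $(r+1)$-th syzygy of rank at most $r$ is free, provided that it has finite projective dimension. We show that this proviso is superfluous on every complex local complete intersection with $r$-rational singularities. The singularities need not be isolated or homogeneous, and the condition on them is optimal for $r\leq 3$. As a consequence, the Evans--Griffith splitting criterion for bundles of rank $r$ on projective space holds unchanged on every smooth complete intersection whose index exceeds $r$ times its largest degree. We also give applications to subvarieties of codimension two.
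\end{abstract}

\section{Introduction}

In \cite{eg} Evans and Griffith discovered that a high syzygy cannot have small rank. Recall that a coherent sheaf $M$ on a scheme $X$ satisfies Serre's condition $(S_k)$ if
$$\depth M_x\geq \min\{k,\dim \sO_{X,x}\}\qquad\text{for all } x\in X.$$
Over a Gorenstein local ring this is the same as being a $k$-th syzygy. We will use their syzygy theorem in the following form.

\begin{theorem}[Evans--Griffith]\label{teg}
Let $R$ be a Gorenstein local domain containing a field. Let $M$ be a finitely generated $R$-module of rank at most $r$ which satisfies $(S_{r+1})$. If $M$ has finite projective dimension, then $M$ is free.
\end{theorem}

Over a polynomial ring this sharpens the criterion of Horrocks \cite{ho}: a bundle $E$ of rank $r$ on $\PP^n$ splits as soon as the modules $H^i_*(E)=\bigoplus_k H^i(E(k))$ vanish for $0<i<r$.

Over a singular ring, finite projective dimension is a strong restriction, and the theorem can fail without it. The spinor bundles on quadrics of small dimension are counterexamples. Ballico and Malaspina \cite{bm} found a substitute on the smooth quadric $\Q_n$: if $H^{n-1}_*(E)$ vanishes too, then $E$ is a sum of line bundles and twisted spinor bundles. The criteria that we know on other complete intersections assume more. On smooth hypersurfaces of dimension at least five, bundles of rank two or three split if \emph{all} their intermediate cohomology vanishes (see \cite{kl}, \cite{krr} and \cite{tr}). The criterion of \v{C}esnavi\v{c}ius \cite{ce} applies in any rank, but it concerns the cohomology of $E\otimes E^\vee$.

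Our purpose is to replace the hypothesis of finite projective dimension by a hypothesis on the singularities alone. Let $\pi:Y\to X$ be a strong log resolution, that is, a projective resolution which is an isomorphism over the smooth locus and for which $D=\pi^{-1}(\Sing X)_{\rm red}$ is a simple normal crossing divisor. Following Friedman and Laza (see \cite{fl} and \cite{mp}), $X$ has \emph{$r$-rational singularities} if the natural maps
$$\Omega^p_X\longrightarrow \dR\pi_*\Omega^p_Y(\log D),\qquad 0\leq p\leq r,$$
are isomorphisms. This does not depend on $\pi$. For a local complete intersection of codimension $c$ in a smooth variety it is equivalent to $\widetilde\alpha(X)>c+r$, where $\widetilde\alpha$ is the minimal exponent (\cite{cdm}, Theorem 1.1). For example, the hypersurface $\sum x_i^{a_i}=0$, with all $a_i\geq 2$, is $r$-rational exactly when $\sum 1/a_i>r+1$. We prove the following.

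\begin{theorem}\label{t1}
Let $X$ be a complex variety which is a local complete intersection with $r$-rational singularities. Let $M$ be a coherent sheaf on $X$ of rank at most $r$. The following conditions are equivalent:
\begin{enumerate}
\item $M$ satisfies $(S_{r+1})$;
\item $M$ is locally free.
\end{enumerate}
\end{theorem}

For $r=1$ this says that $X$ is locally factorial, which is a case of Grothendieck's theorem (\cite{sga}, XI.3.14). So Theorem \ref{t1} is also an analogue of factoriality in higher rank. Applying it to cones we obtain the splitting criterion.

\begin{theorem}\label{t2}
Let $V\subset\PP^N$ be a smooth complete intersection of hypersurfaces of degrees $2\leq d_1\leq\dots\leq d_c$, and let $\iota=N+1-\sum d_i$ be its index. Let $E$ be a vector bundle of rank $r$ on $V$, with $rd_c<\iota$. The following conditions are equivalent:
\begin{enumerate}
\item $H^i_*(E)=0$ for $0<i<r$;
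\item $E\cong\sO_V(a_1)\oplus\dots\oplus\sO_V(a_r)$ for some integers $a_j$.
\end{enumerate}
\end{theorem}

For a fixed multidegree the range of ranks grows linearly with the dimension. On $\Q_n$ it is $r<n/2$, and in this range the vanishing of $H^{n-1}_*(E)$ required in \cite{bm} can be dropped. Both theorems are sharp for $r=1,2,3$ (Remark \ref{rsharp}). We do not claim that they are sharp in higher rank, and we prove nothing about complete intersections of index $\iota\leq rd_c$.

In rank two we obtain statements about subschemes of codimension two. For instance, if $\iota>2d_c$, every projectively normal subcanonical subvariety of codimension two in $V$ is cut out on $V$ by two hypersurfaces.

To prove Theorem \ref{t1} we show that $M$ has finite projective dimension after all. The obstruction to this is carried by the Eisenbud operators $\chi_i\in\Ext^2(M,M)$, which are components of the Atiyah class of $M$. On a suitable resolution $M$ becomes a vector bundle of rank $r$, whose Atiyah class satisfies a Cayley--Hamilton identity of degree $r$. Higher rationality and a vanishing theorem of Le Potier type carry this identity back to $X$, where it becomes $\chi_i^r=0$.

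The use of Le Potier's theorem for the criterion on $\PP^n$ goes back to Ein \cite{ein}, and it is also the tool of \cite{bm}. Vanishing theorems on resolutions that make a module locally free were applied to local algebra by Arapura \cite{ar}. The relation between Atiyah classes and obstruction classes is due to Illusie \cite{il}. The new step is Proposition \ref{pkey}, used together with Proposition \ref{psplit}.

Varieties are irreducible and defined over $\CC$, and $\Omega^p_X$ is the $p$-th exterior power of the sheaf of K\"ahler differentials. Morphisms and tensor products of complexes are taken in the derived category, and we omit shifts from the names of morphisms.

\section{Resolutions that free a sheaf: definition and properties}

In this section $X$ is an affine Gorenstein variety of dimension $m$ with rational singularities, and $j:U\hookrightarrow X$ is its smooth locus. We fix a coherent sheaf $M$ of rank $r\geq 1$ on $X$ which is locally free on $U$. The following terminology comes from \cite{ar}.

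\begin{definition}
A strong log resolution $\pi:Y\to X$ \emph{frees} $M$ if the sheaf $\tM=\pi^*M/\text{torsion}$ is locally free. We denote by $e:\dL\pi^*M\to\tM$ the natural map.
\end{definition}

\begin{remark}\label{rgr}
Such a resolution exists. A surjection $\sO_X^{\mu}\to M$ defines a morphism from $U$ to the Grassmannian $G$ of $r$-dimensional quotients of $\CC^\mu$. By Hironaka's theorem there is a strong log resolution $Y$ on which it extends to a morphism $g:Y\to G$. The sheaf $\pi^*M$ surjects onto the pull-back of the universal quotient bundle, and the kernel is its torsion. So $\tM$ is this pull-back, and in particular it is globally generated.
\end{remark}

We need a relative form of Le Potier's theorem. Since no ample twist is available, we include a proof.

\begin{proposition}\label{pvan}
Let $\pi:Y\to X$ be a strong log resolution and let $E$ be a globally generated vector bundle of rank $r\geq1$ on $Y$. Then $H^q(Y,E\otimes\omega_Y)=0$ for $q\geq r$.
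\end{proposition}

\begin{proof}
We use the relative Kawamata--Viehweg theorem (\cite{kmm}, Theorem 1-2-3) in the following form. Let $Z$ be a smooth variety with a projective morphism to the affine variety $X$ which is generically finite onto its image. Then
\begin{equation}\label{ekv}
H^q(Z,\omega_Z\otimes A)=0\quad\text{for $q>0$ and every globally generated line bundle $A$.}
\end{equation}
In particular $H^q(Y,\omega_Y)=0$ for $q>0$.

Let $W\subset H^0(E)$ be a finite-dimensional subspace which generates $E$, and put
$$I=\Big\{(y,z,s)\in Y\times\PP^{r-1}\times W^r\ :\ \sum z_is_i(y)=0\Big\}.$$
This is a vector bundle over $Y\times \PP^{r-1}$, so it is smooth and irreducible, of dimension $m-1+r\dim W$. Let $I'\subset I$ be the set of points at which $y\in D$ or the vectors $s_1(y),\dots,s_r(y)$ span a space of dimension at most $r-2$. It is a proper closed subset. Hence the general fibre $Z\subset Y\times\PP^{r-1}$ of $I\to W^r$ is empty or smooth of pure dimension $m-1$, and none of its components lies in $I'$. The map $Z\to X$ is injective outside $I'$, so (\ref{ekv}) applies to every component of $Z$.

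Pull back to $Z$ the exact Koszul complex
$$0\to\sO(-1)\to\sO^{\,r}\to\sO(1)^{\binom r2}\to\dots\to\sO(r-1)\to0$$
of $\PP^{r-1}$, and tensor it with $\omega_Z$. By (\ref{ekv}) we get a resolution of $\omega_Z(-1)$ by acyclic sheaves, placed in degrees $0,\dots,r-1$. Therefore
\begin{equation}\label{ez}
H^q(Z,\omega_Z(-1))=0\qquad\text{for } q\geq r.
\end{equation}

On the other hand, $Z$ is the zero scheme of a regular section of $E\boxtimes\sO(1)$, and $\omega_Z$ is the pull-back of $\omega_Y\otimes\det E$. So $\omega_Z(-1)$ has a Koszul resolution on $Y\times\PP^{r-1}$ whose $i$-th term is
$$\big(\omega_Y\otimes\Lambda^{r-i}E\big)\boxtimes\sO(-1-i),\qquad 0\leq i\leq r.$$
The terms with $i\leq r-2$ have zero derived direct image on $Y$. The terms with $i=r-1$ and $i=r$ have only an $(r-1)$-th direct image, equal to $\omega_Y\otimes E$ and $\omega_Y^{\oplus r}$ respectively. We obtain exact sequences
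$$H^q(Y,\omega_Y)^{\oplus r}\to H^q(Y,E\otimes\omega_Y)\to H^q(Z,\omega_Z(-1)),$$
and we conclude by (\ref{ekv}) and (\ref{ez}).
\end{proof}

Let $\pi$ free $M$, and put $\omega_\pi=\omega_Y\otimes\pi^*\omega_X^{-1}=\pi^!\sO_X$. Since $X$ has rational singularities, the trace
$$\Tr:\dR\pi_*\omega_\pi\to\sO_X$$
is an isomorphism. Its inverse is adjoint to a section $u:\sO_Y\to\omega_\pi$, which is an isomorphism over $U$. We denote by
$$v:M\longrightarrow \dR\pi_*(\tM\otimes\omega_\pi)$$
the adjoint of $e\otimes u:\dL\pi^*M\to\tM\otimes\omega_\pi$.

\begin{proposition}\label{psplit}
If $M$ satisfies $(S_{r+1})$ and $\codim\Sing X\geq r+1$, then $v$ has a left inverse in the derived category of $X$.
\end{proposition}

\begin{proof}
Put $K=\dR\pi_*(\tM\otimes\omega_\pi)$ and $C=\dR j_*j^*M$. The restriction of $v$ to $U$ is an isomorphism. So restriction to $U$ gives a morphism $w:K\to C$ such that $w\circ v$ is the natural map $M\to C$.

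At every point of $\Sing X$ the depth of $M$ is at least $r+1$. Hence the local cohomology sheaves ${\mathcal H}^i_{\Sing X}(M)$ vanish for $i\leq r$, which means that the natural map $M\to\tau_{\leq r-1}C$ is an isomorphism. By Proposition \ref{pvan} the complex $K$ has no cohomology in degrees $\geq r$. Thus $w$ factors uniquely through $\tau_{\leq r-1}C\cong M$, and the resulting map $K\to M$ is a left inverse of $v$.
\end{proof}

\section{Atiyah classes on complete intersections}

Now let $X=\Spec R$ be a variety with $R=S/(f_1,\dots,f_c)$, where $S$ is a smooth $\CC$-algebra and $f_1,\dots,f_c$ is a regular sequence. The cotangent complex of $X$ is
$$\LL=\big[\,R^c\xrightarrow{(df_1,\dots,df_c)}\Omega^1_S\otimes R\,\big],$$
placed in degrees $-1$ and $0$. The symmetric group acts on $\LL^{\otimes p}$ with the Koszul sign rule, and $\Lambda^p\LL$ is the largest quotient on which it acts by the sign character. This is a complex of projective modules in degrees $-p,\dots,0$. Its term of degree $-i$ is $\Sym^i(R^c)\otimes_S\Omega_S^{p-i}$, and $H^0(\Lambda^p\LL)=\Omega^p_X$.

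\begin{remark}\label{rpd}
The cohomology of $\Lambda^p\LL$ in negative degrees is supported on $\Sing X$. If $p\leq\codim\Sing X$, it vanishes by the acyclicity lemma \cite{ps}. In this range we identify $\Lambda^p\LL$ with $\Omega^p_X$, and we have
$$\Ext^q_R(\Omega^p_X,R)=0\qquad\text{for } q>p.$$
\end{remark}

A coherent sheaf $M$ on $X$ has an Atiyah class $\at(M):M\to M\otimes\LL[1]$. Iterating it $p$ times and projecting to $\Lambda^p\LL$ gives
$$\at^p(M):M\longrightarrow M\otimes\Lambda^p\LL[p].$$
These classes are defined for bounded above complexes. They commute with morphisms in the derived category and are compatible with derived pull-back (see \cite{il}, IV.2.3, and \cite{bf}, Section 3).

Let $\kappa_i:\LL\to R[1]$ be the projection onto the $i$-th summand of $R^c$, and put
$$\chi_i=(1\otimes\kappa_i)\circ\at(M)\ \in\ \Ext^2_R(M,M).$$
The symmetric group acts on $R[1]^{\otimes p}=R[p]$ by the sign character. So $\kappa_i^{\otimes p}$ factors through a map $\kappa_i^{(p)}:\Lambda^p\LL\to R[p]$, and
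\begin{equation}\label{epow}
(1\otimes\kappa_i^{(p)})\circ\at^p(M)=\pm\chi_i^p\quad\text{in }\Ext^{2p}_R(M,M).
\end{equation}
The next two propositions are known, and we recall why they hold.

\begin{proposition}\label{pfin}
If $\chi_1,\dots,\chi_c$ are nilpotent in $\Ext^*_R(M,M)$, then $M$ has finite projective dimension at every point of $X$.
\end{proposition}

\begin{proof}
Resolve $R$ by the Koszul DG algebra $A=S[\epsilon_1,\dots,\epsilon_c]$, with $\partial\epsilon_i=f_i$, and resolve $M$ by a semi-free DG $A$-module $P$. In a basis of $P$ the differential has a matrix of the form
$$\widetilde\partial+\sum\epsilon_it_i+(\text{terms of higher order in the }\epsilon_i),$$
where $\widetilde\partial$ and the $t_i$ have entries in $S$. The matrix $\widetilde\partial$ lifts the differential of the free resolution $P\otimes_AR$ of $M$, and $\widetilde\partial^{\,2}=-\sum f_it_i$. So, up to sign, the $t_i$ are the operators of Eisenbud \cite{eis}. The Atiyah class is represented, up to sign, by the exterior derivative of the matrix above, and its component along $d\epsilon_i$ reduces to $t_i$ over $R$. Hence $\chi_i$ is the class of $\pm t_i$.

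Let $k(x)$ be the residue field of a closed point. By Gulliksen's theorem, $\Ext^*_R(M,k(x))$ is finitely generated over the polynomial ring in these operators (see \cite{gu} and \cite{as}). If they are nilpotent, then $\Ext^q_R(M,k(x))=0$ for $q\gg0$.
\end{proof}

\begin{proposition}\label{pch}
Let $E$ be a globally generated vector bundle of rank $r$ on a smooth variety $Y$. There are classes $\gamma_l\in H^l(Y,\Omega^l_Y)$ such that
$$\at^r(E)=\sum_{l=1}^r\gamma_l\wedge\at^{r-l}(E)\qquad\text{in }\Ext^r_Y(E,E\otimes\Omega^r_Y).$$
\end{proposition}

\begin{proof}
By compatibility with pull-back we may assume that $Y$ is a Grassmannian and that $E$ is the universal quotient bundle. Then we can compute in Dolbeault cohomology, where $\at(E)$ is represented by a nonzero multiple of the curvature of a Hermitian metric \cite{at}. Locally the curvature is an $r\times r$ matrix of $(1,1)$-forms. These forms commute, so the matrix satisfies its characteristic polynomial. The coefficients of this polynomial are constant multiples of the Chern forms, which are global and closed.
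\end{proof}

We can now transport this identity from a resolution to $X$. No hypothesis on the depth of $M$ is needed here.

\begin{proposition}\label{pkey}
Assume that $X$ has $r$-rational singularities. Let $M$ be a coherent sheaf of rank $r\geq1$ which is locally free on the smooth locus, and let $\pi:Y\to X$ free $M$. Then for every $i$ the composition
$$M\xrightarrow{\ \chi_i^r\ }M[2r]\xrightarrow{\ v\ }\dR\pi_*(\tM\otimes\omega_\pi)[2r]$$
is zero.
\end{proposition}

\begin{proof}
By \cite{cdm}, Corollary 1.3, we have $\codim\Sing X\geq 2r+2$. So Remark \ref{rpd} applies for all $p\leq r$. Fix $i$ and write $\chi=\chi_i$ and $\kappa=\kappa_i^{(r)}:\Omega^r_X\to\sO_X[r]$.

Let $\delta_p:\dL\pi^*\Omega^p_X\to\Omega^p_Y$ be the pull-back of forms. The functoriality of the Atiyah class gives
\begin{equation}\label{efun}
\at^p(\tM)\circ e=(e\otimes\delta_p)\circ\dL\pi^*\at^p(M),\qquad 0\leq p\leq r.
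\end{equation}
For a morphism $\beta:\dL\pi^*F\to F'$ we denote by $\beta^\flat:F\to\dR\pi_*F'$ its adjoint. Since $\Tr$ is an isomorphism, for $p\leq r$ and every $q$ the map
\begin{equation}\label{eadj}
\Hom_Y(\dL\pi^*\Omega^p_X,\omega_\pi[q])\longrightarrow\Ext^q_R(\Omega^p_X,R),\qquad\beta\mapsto\Tr\circ\beta^\flat,
\end{equation}
is bijective. Its inverse is $\alpha\mapsto u\circ\dL\pi^*\alpha$.

We first extend $\kappa$ to $Y$. By $r$-rationality the composition
$$\Omega^r_X\xrightarrow{\ \delta_r^\flat\ }\dR\pi_*\Omega^r_Y\longrightarrow\dR\pi_*\Omega^r_Y(\log D)$$
is an isomorphism, so $\delta_r^\flat$ has a left inverse $\rho$. By Grothendieck duality there is a morphism
$$\psi:\Omega^r_Y\longrightarrow\omega_\pi[r]\qquad\text{with}\qquad\Tr\circ\,\dR\pi_*\psi=\kappa\circ\rho.$$
Then $\Tr\circ(\psi\circ\delta_r)^\flat=\kappa\circ\rho\circ\delta_r^\flat=\kappa$. By (\ref{eadj}) this means that
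\begin{equation}\label{etop}
\psi\circ\delta_r=u\circ\dL\pi^*\kappa.
\end{equation}

Next we show that $\psi$ kills the lower terms of the Cayley--Hamilton identity. Let $\gamma_l$ be the classes given by Proposition \ref{pch} for $\tM$. For $1\leq l\leq r$ consider the composition
$$\beta_l:\ \dL\pi^*\Omega^{r-l}_X\xrightarrow{\ \delta_{r-l}\ }\Omega^{r-l}_Y\xrightarrow{\ \gamma_l\wedge\ }\Omega^r_Y[l]\xrightarrow{\ \psi\ }\omega_\pi[r+l].$$
By (\ref{eadj}) it corresponds to an element of $\Ext^{r+l}_R(\Omega^{r-l}_X,R)$. This group vanishes by Remark \ref{rpd}, so $\beta_l=0$. From Proposition \ref{pch} and (\ref{efun}) we get
$$(1\otimes\psi)\circ\at^r(\tM)\circ e=\sum_{l=1}^r\pm(e\otimes\beta_l)\circ\dL\pi^*\at^{r-l}(M)=0.$$
On the other hand, (\ref{efun}), (\ref{etop}) and (\ref{epow}) give
\begin{align*}
(1\otimes\psi)\circ\at^r(\tM)\circ e&=\big(e\otimes(\psi\circ\delta_r)\big)\circ\dL\pi^*\at^r(M)\\
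&=(e\otimes u)\circ\dL\pi^*\big((1\otimes\kappa)\circ\at^r(M)\big)\\
&=\pm(e\otimes u)\circ\dL\pi^*(\chi^r).
\end{align*}
Hence $(e\otimes u)\circ\dL\pi^*(\chi^r)=0$. The adjoint of this morphism is $v\circ\chi^r$.
\end{proof}

\section{The Evans--Griffith criterion on complete intersections}

We now combine the two preceding sections.

\begin{proof}[Proof of Theorem \ref{t1}]
Since $X$ is Cohen--Macaulay, $(2)$ implies $(1)$.

Assume $(1)$. Then $M$ is torsion free, so it is zero if its rank is zero. Both $r$-rationality and $(S_{r+1})$ become weaker when $r$ decreases, so we may assume that $M$ has rank exactly $r\geq1$. The statement is local, so we may also assume that $X$ is as in Section 3.

By Theorem \ref{teg}, $M$ is locally free on the smooth locus. Let $\pi$ be a resolution which frees $M$ (Remark \ref{rgr}). By Proposition \ref{pkey} we have $v\circ\chi_i^r=0$ for every $i$. Since $\codim\Sing X\geq 2r+2$, the morphism $v$ has a left inverse by Proposition \ref{psplit}. Therefore
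$$\chi_1^r=\dots=\chi_c^r=0.$$
By Proposition \ref{pfin}, $M$ has finite projective dimension at every point. A second application of Theorem \ref{teg} shows that $M$ is locally free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $n=\dim V$. We have $n\geq\iota>2r$, and $H^i_*(\sO_V)=0$ for $0<i<n$. So $(2)$ implies $(1)$.

For the converse we check that the affine cone $X=\Spec R$ over $V$ has $r$-rational singularities. The blow-up of the vertex is a strong log resolution
$$\pi:Y=\Spec_V\Big(\bigoplus_{k\geq0}\sO_V(k)\Big)\longrightarrow X.$$
The bundle $\Omega^1_Y(\log D)$ is the pull-back of the bundle
$$\sP=\coker\Big(\bigoplus_{i=1}^c\sO_V(-d_i)\xrightarrow{(df_1,\dots,df_c)}\sO_V(-1)^{N+1}\Big)$$
on $V$. Hence
$$\dR\Gamma\big(Y,\Omega^p_Y(\log D)\big)=\bigoplus_{k\geq0}\dR\Gamma\big(V,\Lambda^p\sP\otimes\sO_V(k)\big).$$
Let $p\leq r$. The bundle $\Lambda^p\sP$ is resolved by the sheafification of the graded complex $\Lambda^p\LL$. The terms of $\Lambda^p\LL$ are sums of modules $R(-a)$ with $0\leq a\leq pd_c<\iota$. As $\omega_V=\sO_V(-\iota)$, for such $a$ and for $k\geq0$ the sheaf $\sO_V(k-a)$ has no higher cohomology. Moreover $\bigoplus_{k\geq0}H^0(\sO_V(k-a))=R(-a)$. So the natural map
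$$\Lambda^p\LL\longrightarrow\dR\pi_*\Omega^p_Y(\log D)$$
is an isomorphism. By Remark \ref{rpd} its source is $\Omega^p_X$. Thus $X$ has $r$-rational singularities.

Now assume $(1)$ and put $M=H^0_*(E)$. This is a finitely generated graded $R$-module of rank $r$, and it is locally free away from the vertex $\mathfrak m$. We have $H^0_{\mathfrak m}(M)=H^1_{\mathfrak m}(M)=0$ and $H^{i+1}_{\mathfrak m}(M)=H^i_*(E)=0$ for $0<i<r$. So $M$ satisfies $(S_{r+1})$, and it is projective by Theorem \ref{t1}. Being graded, it is a sum of modules $R(a_j)$. This gives $(2)$.
\end{proof}

Theorem \ref{t1} can also be read as a bound on the singularities in terms of the modules that they carry.

\begin{corollary}
Let $X$ be a local complete intersection subvariety of codimension $c$ in a smooth variety. Every maximal Cohen--Macaulay sheaf on $X$ which is not locally free has rank at least $\widetilde\alpha(X)-c$. The same holds for every sheaf of rank $r$ which satisfies $(S_{r+1})$ and is not locally free.
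\end{corollary}

\begin{proof}
If the rank $r$ is smaller than $\widetilde\alpha(X)-c$, then $X$ has $r$-rational singularities by \cite{cdm}, Theorem 1.1. So Theorem \ref{t1} applies.
\end{proof}

\begin{remark}\label{rsharp}
The quadric $\Q_{2r}$ has $\iota=2r=rd_c$. Its cone has minimal exponent $r+1$, so it is $r$-Du Bois and $(r-1)$-rational, but not $r$-rational (see \cite{mp}). For $r=1,2,3$ this quadric carries a bundle of rank $r$ which satisfies condition $(1)$ of Theorem \ref{t2} but not condition $(2)$.

On $\Q_2$ and $\Q_4$ we take a spinor bundle. On $\Q_6$ a globally generated spinor bundle $\Sigma$ of rank $4$ has a nowhere vanishing section \cite{ot}, which gives an exact sequence
$$0\to\sO\to\Sigma\to E\to0.$$
Here $E$ has rank $3$ and $H^i_*(E)=0$ for $1\leq i\leq4$. It does not split, since otherwise $\Sigma$ would.

So for $r\leq3$ the inequality in Theorem \ref{t2} cannot be relaxed to $rd_c\leq\iota$. Likewise ``$r$-rational'' cannot be replaced by ``$r$-Du Bois'' in Theorem \ref{t1}.
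\end{remark}

We end with rank two. On smooth varieties the following statements are classical consequences of the syzygy theorem.

\begin{proposition}\label{ptwo}
Let $X$ be a local complete intersection with $2$-rational singularities. Let $Z\subset X$ be a closed subscheme of pure codimension two without embedded points.
\begin{enumerate}
\item If $Z$ is locally defined by three equations, then $Z$ is Cohen--Macaulay.
\item If the scheme $Z$ satisfies $(S_2)$ and $\omega_Z$ is invertible, then $Z$ is locally defined by two equations.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements are local. Note that $X$ is regular in codimension five.

$(1)$ Let $M$ be the kernel of a surjection $\sO_X^3\to I_Z$. It has rank two. It is free at the points outside $Z$ and at the points of codimension two. At any other point $\sO_Z$ has positive depth, so $M$ has depth at least three. By Theorem \ref{t1}, $M$ is locally free. Hence $\sO_Z$ has projective dimension two, and $Z$ is Cohen--Macaulay.

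$(2)$ A local generator of ${\mathcal E}xt^1(I_Z,\sO_X)\cong\omega_Z\otimes\omega_X^{-1}$ defines an extension
$$0\to\sO_X\to M\to I_Z\to0$$
with ${\mathcal E}xt^1(M,\sO_X)=0$. Outside $Z$ the sheaf $M$ is locally free. At a point of $Z$ of codimension at most three in $X$, the variety $X$ is regular and $Z$ is Cohen--Macaulay. So $M$ has projective dimension at most one there, and it is free by the vanishing of ${\mathcal E}xt^1(M,\sO_X)$. At the other points of $Z$ the depth of $\sO_Z$ is at least two, so $I_Z$ and $M$ have depth at least three. By Theorem \ref{t1}, $M$ is locally free of rank two.
\end{proof}

\begin{corollary}
Let $V$ be as in Theorem \ref{t2}, with $\iota>2d_c$. Let $Z\subset V$ be a projectively normal subvariety of codimension two such that $\omega_Z\cong\sO_Z(k)$ for some $k$. Then $Z$ is the complete intersection of $V$ with two hypersurfaces.
\end{corollary}

\begin{proof}
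The cone over $V$ has $2$-rational singularities, as we saw in the proof of Theorem \ref{t2}. The cone over $Z$ is normal and its canonical module is free. By Proposition \ref{ptwo} its ideal is generated by two elements at the vertex. Being homogeneous, it is generated by two forms.
\end{proof}

\end{document}
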